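\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Nm}{\operatorname{Nm}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\title{On sets avoiding a value of a quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local-global principle for sets whose differences avoid a given value of a quadratic form in at least three variables over a number field. The largest density of such a set, and the chromatic number of the associated graph, are determined by the places at which the form is anisotropic. It follows that the unit distance graphs of $\Q^d$ and $\R^d$ have the same chromatic number for every $d\geq 5$. It also follows that, for $d\geq 3$, density bounds for measurable sets avoiding distance one apply to arbitrary colourings. For example, $\chi(\R^3)\geq 7$ and $\chi(\Q^5)\geq 17$. The proof rests on a rigidity theorem for measures on an adelic solenoid which are invariant under the rational rotations of a plane.
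\end{abstract}
\maketitle

\section{Introduction}

Throughout, $F$ is a number field, $Q$ is a non-degenerate quadratic form on $V=F^d$, and $r\neq 0$ is a value taken by $Q$ on $V$. For a field $L\supset F$, let $\G(L)$ be the graph on $L^d$ in which $x$ and $y$ are joined when $Q(x-y)=r$. Thus a set $E\subset V$ is independent exactly when $r\notin Q(E-E)$.

For a graph $\G$ we write $\chi(\G)$ for its chromatic number, and $\alpha(\G)$ for its \textit{independence ratio}. This is the infimum of $|A'|/|A|$ over all non-empty finite sets of vertices $A$, where $A'$ is a largest independent subset of $A$. Clearly $\chi\geq 1/\alpha$. In a \textit{product} of graphs, two vertices are joined when they are joined in every coordinate. Finally, $\Sigma$ is the set of places $v$ of $F$ at which $Q$ is \textit{anisotropic}, that is, has no non-trivial zero over the completion $F_v$. This set is finite when $d\geq 3$.

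We prove the following local-global principle.
\medskip

\noindent \textbf{Main Theorem.} \textit{Let $d\geq 3$. If $\Sigma$ is non-empty, then
\[
\alpha(\G(F))=\max_{v\in\Sigma}\alpha(\G(F_v)),\qquad
\chi(\G(F))=\chi\Big(\prod_{v\in\Sigma}\G(F_v)\Big).
\]
If $\Sigma$ is empty, then $\alpha(\G(F))=0$.}
\medskip

Fish \cite{Fi} showed that $xy-z^2$ takes every integer value on a Bohr-zero non-periodic set. Results of this kind for difference sets are due to Bj\"orklund and Fish \cite{BF}, Bj\"orklund and Bulinski \cite{BB}, and Bulinski and Fish \cite{BuF}; see also \cite{Da}, and \cite{GL} for the form $xy$. These works show that certain quadrics cannot be avoided. In the other direction, at a place $v\in\Sigma$ the quadric $Q=r$ is compact, and this produces large independent sets and finite colourings; see \cite{Wo,BP,Mad}. Main Theorem says that nothing better than the local constructions is possible.

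When $Q$ is the sum of $d$ squares and $r=1$, we write $\chi(L^d)$ and $\alpha(L^d)$ for the two invariants of the unit distance graph $\G(L)$.

\begin{cor}\label{cor1}
For every $d\geq 5$ we have $\chi(\Q^d)=\chi(\R^d)$. For every $d\geq 3$ we have $\chi(\Q(\sqrt2)^d)=\chi(\R^d)$. The same equalities hold for $\alpha$.
\end{cor}

Indeed, a form in five or more variables is isotropic at every finite place. Over $\Q(\sqrt2)$ the sum of three squares is already isotropic at every finite place, because Hamilton's quaternions split over every quadratic extension of $\Q_2$. So $\Sigma$ consists of the real places, and the square of a graph has the same chromatic number as the graph. The first statement is false for $d=2,3,4$, where $\chi(\Q^d)=2,2,4$ by \cite{Wo,BP}.

Let $m_1(\R^d)$ be the supremum of the upper densities of Lebesgue measurable subsets of $\R^d$ that avoid distance one, i.e., contain no two points at distance one. Our method also removes the gap between arbitrary and measurable sets.

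\begin{thm}\label{meas}
Let $d\geq 3$. Then $\alpha(\R^d)=m_1(\R^d)$. Moreover, $\chi(\R^d)$ is the least number of measurable sets avoiding distance one which cover almost all of $\R^d$.
\end{thm}

Harmonic analysis gives strong upper bounds for $m_1$. By \cite{DOV}, for $d=3,\dots,8$ the number $m_1(\R^d)$ is smaller than $0.154$, $0.099$, $0.0625$, $0.0451$, $0.0261$ and $0.0191$, respectively. By \cite{BPT}, $m_1(\R^d)\leq(1.268+o(1))^{-d}$. We therefore obtain the following.

\begin{cor}\label{cor2}
For $d=3,4,5,6,7,8$, the number $\chi(\R^d)$ is at least $7$, $11$, $17$, $23$, $39$, $53$, respectively. For $d\geq 5$ the same bounds hold for $\chi(\Q^d)$, and $\chi(\Q^d)=\chi(\R^d)\geq(1.268+o(1))^d$.
\end{cor}

This should be compared with the bounds $\chi(\R^3)\geq 6$ \cite{Ne}, $\chi(\Q^5)\geq 8$ \cite{Ci} and $\chi(\R^d)\geq(1.239+o(1))^d$ \cite{Ra}, which come from explicit finite graphs.

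Magyar \cite{Mag} proved that a set $E\subset\Z^d$, $d\geq5$, of positive upper Banach density $d^*(E)$ realises as distances all large multiples of some integer. How large they must be depends on $E$. We can identify the exact density at which this dependence disappears.

\begin{cor}\label{cor3}
Let $d\geq 5$. For every $\delta>m_1(\R^d)$ there is $k\geq1$ such that every $E\subset\Z^d$ with $d^*(E)\geq\delta$ realises all positive multiples of $k$ as distances. On the other hand, every positive distance is avoided by some $E\subset \Z^d$ with $d^*(E)\geq m_1(\R^d)$.
\end{cor}

For the first claim, take a finite $A\subset\Q^d$ whose independent subsets have fewer than $\delta|A|$ points, and let $k$ be a common denominator of $A$. For each $n\geq1$, some translate of $knA$ has at least $\delta|A|$ points in $E$. For the second claim, each lattice cube has a subset of relative size at least $\alpha(\R^d)$ avoiding the given distance. Take the union of such subsets over growing cubes placed far apart.
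\medskip

To state the main technical result we need a form of Furstenberg's correspondence. Fix $k\geq1$ and a set $I\subset\{1,\dots,k\}$. For a locally compact abelian group $H$, an \textit{$H$-system} consists of:
\begin{itemize}
\item a probability space $(\Omega,\eta)$;
\item a strongly continuous unitary representation $\tau$ of $H$ on $L^2(\eta)$, by operators which fix the constants and preserve non-negativity;
\item non-negative functions $f_1,\dots,f_k$ with $f_1+\dots+f_k=1$.
\end{itemize}
When $H$ is the discrete group $V$, we require $\tau$ to come from a measure-preserving action. The numbers $\delta_i=\int f_i\,d\eta$ are the \textit{densities} of the system. The system \textit{avoids} a set $D\subset H$ if
\[
\langle \tau_uf_i,f_i\rangle=0\quad\mbox{ for all } u\in D,\ i\in I.
\]
Let $S=\{u\in V \,|\, Q(u)=r\}$, and let $S_v$ be the same quadric in $V_v=F_v^d$. We will use two $V$-systems which avoid $S$.
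\begin{itemize}
\item[(a)] Suppose that $\G(F)$ has a proper $k$-colouring. The compact space of all such colourings carries a translation-invariant probability measure. Let $f_i$ be the indicator of the event that $0$ has colour $i$, and let $I=\{1,\dots,k\}$.
\item[(b)] Choose a largest independent subset in each term of a F\o lner sequence of $V$, average its translates, and pass to a weak$^*$ limit. This gives an invariant random independent set. Let $f_1$ be the indicator of the event that it contains $0$, and let $f_2=1-f_1$, $I=\{1\}$. Then $\delta_1\geq\alpha(\G(F))$.
\end{itemize}

\begin{thm}\label{techn}
Let $d\geq3$ and $V_\Sigma=\prod_{v\in\Sigma}V_v$. For every $V$-system avoiding $S$ there is a $V_\Sigma$-system with the same densities which avoids $\prod_{v\in\Sigma}S_v$.
\end{thm}

In \cite{Fi,BF,BB} the spectral measure of a set is moved by the integer points of a symmetry group. For a definite form there are only finitely many of these, so we use rational points instead. For the Euclidean plane, a passage from arbitrary colourings to measurable ones appears in a recent preprint of OpenAI \cite{OA}. There one averages over the isometries of the algebraic plane and projects onto the continuous part of the spectrum. We follow this outline, with two obstacles to overcome. The rotation group is not amenable when $d\geq3$, and over a fixed number field the finite places contribute to the spectrum.

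Our rigidity theorem, Theorem \ref{rigid}, combines an argument of Host \cite{Ho} with a counting idea of Bourgain and Lindenstrauss \cite{BL}. Einsiedler and Fish \cite{EF} used that idea on the circle, and a related topological statement for $\Q(i)$ is due to Manners \cite{Man}. All of these arguments are given in full below. We do not treat $d=2$, where $\Sigma$ can be infinite.
\medskip

We now deduce Main Theorem from Theorem \ref{techn}.
\medskip

\noindent \textbf{Proof of Main Theorem.} If $\Sigma$ is empty, then $V_\Sigma=\{0\}$ and the empty product of quadrics is $\{0\}$. Theorem \ref{techn}, applied to the system (b), gives $\langle f_1,f_1\rangle=0$. Hence $\delta_1=0$ and $\alpha(\G(F))=0$.

Let $\Sigma$ be non-empty, and denote the product graph by $\G_\Sigma$. Since $\G(F)$ embeds in $\G_\Sigma$ and in each $\G(F_v)$, we have $\chi(\G(F))\leq\chi(\G_\Sigma)$ and $\alpha(\G(F))\geq\alpha(\G(F_v))$.

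For the reverse inequalities, take the $V_\Sigma$-system given by Theorem \ref{techn} and a finite set $A\subset V_\Sigma$. Put
\[
A_i(\omega)=\{a\in A \,|\, \tau_af_i(\omega)>0\}.
\]
Almost surely these sets cover $A$. If $a,a'$ are joined and $i\in I$, then the non-negative functions $\tau_af_i$ and $\tau_{a'}f_i$ are orthogonal. So $A_i(\omega)$ is almost surely independent. Since $0\leq\tau_af_i\leq1$, each $a\in A$ lies in $A_i(\omega)$ with probability at least $\delta_i$.

Starting from (a), we find that every finite subgraph of $\G_\Sigma$ is $k$-colourable. By compactness, so is $\G_\Sigma$.

Starting from (b), we find that every finite subgraph of $\G_\Sigma$ has fractional chromatic number at most $1/\delta$, where $\delta=\alpha(\G(F))$; we may assume that $\delta>0$. Suppose that $\alpha(\G(F_v))<\delta$ for all $v\in\Sigma$. Then each $\G(F_v)$ has a finite subgraph with fractional chromatic number larger than $1/\delta$. By a theorem of Zhu \cite{Zh}, the fractional chromatic number of a product of finite graphs is the minimum of those of the factors. This is a contradiction.
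\qed
\medskip

\noindent \textit{Organisation of the paper.} Section \ref{sec2} contains the rigidity theorem for the rational rotations of a plane. Section \ref{sec3} uses it to prove Theorems \ref{techn} and \ref{meas}.

\section{Measures invariant under the rational rotations of a plane}\label{sec2}

In this section $K$ is a quadratic extension of $F$, with conjugation $a\mapsto\bar a$ and ring of integers $\Oo_K$. We put
\[
T=\{t\in K \,|\, t\bar t=1\},\qquad N=[K:\Q].
\]
Fix a finite place $v_0$ of $F$ which splits in $K$ into two places $w,\bar w$. Let $\p$ be the prime ideal of $w$, let $q$ be its norm, and let $\Oo_w$ be the ring of integers of $K_w$.

Let $\A_K$ be the ring of adeles, and let $\psi$ be the standard character of the compact group $X=\A_K/K$. The pairing $(a,x)\mapsto\psi(ax)$ identifies $X$ with the dual of the discrete group $K$, and $T$ acts on $X$ by multiplication. We denote by $Y$ the image in $X$ of the subgroup
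\[
\{y\in\A_K \,|\, y_w=y_{\bar w}=0\}.
\]
This is a $T$-invariant $\sigma$-compact subset of $X$.

\begin{thm}\label{rigid}
Let $\sigma$ be a finite $T$-invariant Borel measure on $X$ with $\sigma(Y)=0$. Then $\int\psi(ax)\,d\sigma(x)=0$ for every non-zero $a\in K$. In other words, $\sigma$ is a multiple of Haar measure.
\end{thm}

We begin with a supply of elements of $T$.

\begin{lem}\label{elements}
\begin{enumerate}
\item The group $T$ is dense in $K_w$.
\item There is $C_0\geq1$ such that, for arbitrarily large $m$, some $h\in T$ satisfies $h\Oo_K=\p^m\bar\p^{-m}$ and has all its archimedean absolute values in $[C_0^{-1},C_0]$.
\item Fix $\theta\in\Oo_K\setminus F$, and put $t_j=(j+\theta)/(j+\bar\theta)$. Then $j\mapsto t_j$ is a bijection from $F$ to $T\setminus\{1\}$, and
\begin{equation}\label{diff}
(j+\bar\theta)(j'+\bar\theta)(t_j-t_{j'})=(j-j')(\bar\theta-\theta).
\end{equation}
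\end{enumerate}
\end{lem}
\begin{proof}
For (1), let $z\in K_w^\times$. Choose $\beta\in K$ close to $z$ at $w$ and close to $1$ at $\bar w$. Then $\beta/\bar\beta$ is close to $z$ at $w$.

For (2), let $m$ be a multiple of the class number and write $\p^m=\beta\Oo_K$. By Dirichlet's unit theorem we may choose $\beta$ so that the ratios of its archimedean absolute values are bounded independently of $m$. Take $h=\beta/\bar\beta$.

In (3), the identity is a direct computation and gives injectivity. Surjectivity is Hilbert's Theorem 90.
\end{proof}

Let $\sigma$ be a $T$-invariant probability measure on $X$. For $n\in\Z$, we regard $U_n=\p^n\Oo_w\subset K_w$ as a compact subgroup of $X$. Let $\sigma^n_x$ be the conditional measure of $\sigma$ on the coset $x+U_n$. For $n\leq l$ put
\[
p_{n,l}(x)=\sigma^n_x(x+U_l).
\]
The index $[U_n:U_l]$ is finite, so $p_{n,l}>0$ almost everywhere. If $t\in T$ has valuation $c$ at $w$, then $tU_n=U_{n+c}$. Hence, almost everywhere,
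\begin{equation}\label{cocycle}
p_{n,l}\,p_{l,l'}=p_{n,l'},\qquad p_{n+c,l+c}(tx)=p_{n,l}(x).
\end{equation}
The sequence $p_{-n,0}(x)$ is therefore non-increasing in $n$. Define
\[
X_0=\{x\in X \,|\, p_{-n,0}(x)\to0 \mbox{ as } n\to\infty\}.
\]
By (\ref{cocycle}), replacing the second index $0$ by any other integer changes $X_0$ only by a null set. In particular, $X_0$ is $T$-invariant up to a null set. Theorem \ref{rigid} follows at once from the next two propositions.

\begin{pro}\label{host}
For every non-zero $a\in K$ we have $\int_{X_0}\psi(ax)\,d\sigma(x)=0$.
\end{pro}
\begin{proof}
Denote the integral by $J$. It does not change if $a$ is replaced by $ta$, $t\in T$. Conditioning on the cosets of $U_{-n}$ and applying the Cauchy--Schwarz inequality, we get
\[
|J|^2\leq\int_{X_0}\int_{X_0}\psi(ta(x-x'))\,d\sigma^{-n}_x(x')\,d\sigma(x).
\]
Here $z=x-x'$ lies in $U_{-n}\subset K_w$. For such $z$ and for $s\in\Oo_w^\times$, the value $\psi(saz)$ depends only on the class of $s$ modulo an open subgroup of $\Oo_w^\times$ determined by $a$ and $n$. By Lemma \ref{elements}(1), every class contains an element of $T$. Averaging over one such element from each class replaces the integrand by
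\[
\kappa(z)=\int_{\Oo_w^\times}\psi(saz)\,ds,
\]
where $ds$ is the Haar probability measure.

The function $\kappa$ is a linear combination of the integrals of $s\mapsto\psi(saz)$ over the additive groups $\Oo_w$ and $\p\Oo_w$. So it vanishes outside some $U_c$, where $c$ depends only on $a$. As $|\kappa|\leq1$, for large $n$ we obtain
\[
|J|^2\leq\int_{X_0}p_{-n,c}\,d\sigma.
\]
The right hand side tends to zero by dominated convergence.
\end{proof}

\begin{pro}\label{count}
If $\sigma(X\setminus X_0)>0$, then $\sigma(Y)>0$.
\end{pro}
\begin{proof}
Let $\sigma_1$ be the normalised restriction of $\sigma$ to $X\setminus X_0$. It is $T$-invariant. Put $\eps=1/(10N)$, and take $m$ and $h$ from Lemma \ref{elements}(2) with
\begin{equation}\label{mlarge}
2C_0^N\leq q^{\eps m}.
\end{equation}
Write $L_n=q^{mn}$. Implied constants below are independent of $n$. Let $B_n$ be the set of adeles which are integral at every finite place, lie in $U_{mn}$ at $w$, and have absolute value at most $1$ at every archimedean place. We use the same letter for a set of adeles and for its image in $X$.
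\medskip

\noindent\textit{Step 1: a compact set on which $U_{-m}$ acts like $U_0$.} By (\ref{cocycle}),
\[
p_{-mn,0}(x)=\prod_{j=0}^{n-1}p_{-m,0}(h^jx).
\]
Outside $X_0$ this product has a positive limit, so its factors tend to $1$. Poincar\'e recurrence now gives $p_{-m,0}=1$ almost everywhere for $\sigma_1$. That is, $\sigma_x^{-m}$ is concentrated on $x+U_0$. Since $\sigma^{-m}_x$ depends only on $x+U_{-m}$, there is a compact set $Z\subset X$ with $\sigma_1(Z)>1-\eps/2$ such that $Z-Z$ does not meet $U_{-m}\setminus U_0$.

Let $\mathfrak a$ be a non-zero ideal of $\Oo_K$. Denote by $\Theta(\rho)$ the set of adeles which vanish at $w$, lie in the completion of $\mathfrak a$ at every other finite place, and have absolute value at most $\rho$ at every archimedean place. The sets $Z-Z$ and $U_{-m}\setminus U_0$ are compact. So we can fix $\mathfrak a$ and $0<\rho\leq1$ such that, in $X$,
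\begin{equation}\label{sep}
(Z-Z)\cap\big((U_{-m}\setminus U_0)+\Theta(\rho)\big)=\emptyset.
\end{equation}
The element $h^{-1}$ is integral at all finite places other than $w$. Hence
\begin{equation}\label{contract}
h^{-j}\Theta(\rho C_0^{-n})\subset\Theta(\rho)\quad\mbox{ for }0\leq j\leq n.
\end{equation}

\noindent\textit{Step 2: small boxes have large measure.} Let $Z^*$ be the set of all $x$ such that
\[
\big|\{1\leq j\leq n \,|\, h^{-j}x\notin Z\}\big|\leq\eps n\quad\mbox{ for every } n\geq1.
\]
By the maximal ergodic inequality, $\sigma_1(Z^*)\geq1/2$.

Fix $n$. The group $X$ is covered by $O(C_0^{Nn})$ translates of the set $U_0+\Theta(\rho C_0^{-n}/2)$. Fix one such translate, by a point $x_*$ say, and a set $\Lambda\subset\{1,\dots,n\}$ with $|\Lambda|\leq\eps n$. Consider the points $x$ of this translate for which $h^{-j}x\in Z$ for all $j\in\{1,\dots,n\}\setminus \Lambda$. Write each of them as
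\[
x=x_*+z+y,\qquad z\in U_0,\quad y\in\Theta(\rho C_0^{-n}/2).
\]
Suppose that two of them, $x$ and $x'$, satisfy $z-z'\in U_{m(j-1)}$, where $1\leq j\leq n$. Then $h^{-j}(z-z')\in U_{-m}$, and $h^{-j}(y-y')\in\Theta(\rho)$ by (\ref{contract}). If $j\notin \Lambda$, then $h^{-j}(x-x')\in Z-Z$, and (\ref{sep}) forces $z-z'\in U_{mj}$. If $j\in \Lambda$, we use only that $[U_{m(j-1)}:U_{mj}]=q^m$. By induction on $j$, the elements $z$ fall into at most $q^{m|\Lambda|}\leq L_n^{\eps}$ classes modulo $U_{mn}$.

There are at most $2^n$ choices of $\Lambda$. By (\ref{mlarge}), the set $Z^*$ is thus covered by $O(L_n^{2\eps})$ sets, in each of which any two points differ by an element of $B_n$. If such a set contains $x$, it is contained in $x+B_n$. Therefore the points $x\in Z^*$ with $\sigma_1(x+B_n)<L_n^{-3\eps}$ have total measure $O(L_n^{-\eps})$. By the Borel--Cantelli lemma, $\sigma_1$-almost every $x\in Z^*$ satisfies
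\begin{equation}\label{heavy}
\sigma_1(x+B_n)\geq L_n^{-3\eps}\quad\mbox{ for all large }n.
\end{equation}

\noindent\textit{Step 3: such points vanish at $w$.} Let $x$ satisfy (\ref{heavy}), and lift it to $\tilde x\in\A_K$. Put $M_n=\lfloor L_n^{3\eps}\rfloor+1$. The sets $t_j(x+B_n)$, $j=1,\dots,M_n$, all have the same measure, so for large $n$ two of them meet. Say $t_j(x+y)=t_{j'}(x+y')$ in $X$, where $j\neq j'$ and $y,y'\in B_n$. Clearing denominators with (\ref{diff}), we obtain
\[
c_n\tilde x=\xi_n+y_n,\qquad \xi_n\in K,
\]
where
\[
c_n=(j-j')(\bar\theta-\theta),\qquad
y_n=(j'+\theta)(j+\bar\theta)y'-(j+\theta)(j'+\bar\theta)y.
\]
Here $c_n$ is a non-zero element of $\Oo_K$, of size $O(M_n)$ at the archimedean places. The adele $y_n$ is integral at all finite places, lies in $U_{mn}$ at $w$, and has size $O(M_n^2)$ at the archimedean places.

Comparing two consecutive values of $n$ gives
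\[
c_{n+1}\xi_n-c_n\xi_{n+1}=c_ny_{n+1}-c_{n+1}y_n.
\]
The left hand side lies in $K$. The right hand side shows that it belongs to $\p^{mn}$ and that its norm is $O(L_n^{9N\eps})=O(L_n^{9/10})$. A non-zero element of $\p^{mn}$ has norm at least $L_n$ in absolute value, so both sides vanish for large $n$.

Consequently $\xi=\xi_n/c_n$ is eventually independent of $n$, and $\tilde x-\xi=y_n/c_n$. With the normalised absolute value at $w$,
\[
|\tilde x-\xi|_w\leq L_n^{-1}|\Nm_{K/\Q}(c_n)|=O(L_n^{-7/10})\to0.
\]
Thus $x$ lies in the image of $\A'=\{y\in\A_K \,|\, y_w=0\}$.
\medskip

\noindent\textit{Step 4: they also vanish at $\bar w$.} The map $\A'\to X$ is continuous, injective and $T$-equivariant, and $\A'$ is $\sigma$-compact. We have shown that its image has positive measure. So the restriction of $\sigma$ to this image lifts to a non-zero finite $h$-invariant measure on $\A'$. Multiplication by $h$ multiplies $|y|_{\bar w}$ by $q^m$. By Poincar\'e recurrence, $y_{\bar w}=0$ almost everywhere. Hence $\sigma(Y)>0$.
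\end{proof}

\section{Proofs of Theorems \ref{techn} and \ref{meas}}\label{sec3}

Let $d\geq3$. We first choose the planes in which we will rotate, and the place $v_0$.

Let $W_1\subset V$ be a line on which $Q$ is non-zero. Suppose that a non-degenerate subspace $W_j$ of dimension $j<d$ has been chosen. One of $W_j$ and $W_j^\perp$ has dimension at least two. That space is isotropic at some finite place, so $Q$ takes values of both even and odd valuation on it. We can therefore find $e\in W_j$ and $e'\in W_j^\perp$ such that $-Q(e)Q(e')$ is not a square in $F$. Then $P_j=Fe+Fe'$ is an anisotropic plane, and we put
\begin{equation}\label{flag}
W_{j+1}=W_j\oplus Fe'=(W_j\cap P_j^\perp)\oplus P_j.
\end{equation}
Notice that $W_1\cap P_1^\perp=\{0\}$ and $W_d=V$.

Each $P_j$ can be identified with a quadratic extension $K_j$ of $F$ so that $Q$ becomes a multiple of the norm. The group of norm one elements of $K_j$ then acts isometrically on $V$, by multiplication on $P_j$ and trivially on $P_j^\perp$. Fix a finite place $v_0$ of $F$ which splits in all the fields $K_j$. The form $Q$ is isotropic at $v_0$, so $v_0\notin\Sigma$.

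Let $\A$ be the ring of adeles of $F$ with the place $v_0$ omitted. Every subspace $W\subset V$ is dense in $W_\A=W\otimes_F\A$, by strong approximation for the additive group. From now on, convergence and continuity on $W$ refer to the topology of $W_\A$. Given a $V$-system, let
\[
\Hh_W=\{g\in L^2(\eta) \,|\, \|\tau_ug-g\|\to0\mbox{ as }u\to0\mbox{ in }W\}.
\]
We say that the system is \textit{continuous along $W$} if all the functions $f_i$ lie in $\Hh_W$. Continuity along two independent subspaces implies continuity along their sum.

Recall that the \textit{spectral measure} of $g\in L^2(\eta)$ is the measure $\sigma_g$ on the dual $\widehat V$ of the discrete group $V$ which satisfies
\[
\langle\tau_ug,g\rangle=\int\xi(u)\,d\sigma_g(\xi),\quad u\in V.
\]

\begin{lem}\label{cont}
The space $\Hh_W$ is the $L^2$-space of an invariant $\sigma$-algebra. It consists of those $g$ for which $\sigma_g$ is concentrated on the characters whose restriction to $W$ is continuous.
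\end{lem}
\begin{proof}
The subspace $\Hh_W$ is closed and $\tau$-invariant. It contains the constants, and it is stable under complex conjugation and under $g\mapsto|g|$. This gives the first statement.

If $\sigma_g$ is concentrated on the stated characters, then $g\in\Hh_W$ by dominated convergence. Conversely, let $g\in\Hh_W$. The positive definite function $u\mapsto\langle\tau_ug,g\rangle$ is uniformly continuous on $W$, so it extends to $W_\A$. By Bochner's theorem it is the Fourier transform of a measure on the dual of $W_\A$. By uniqueness, this measure and $\sigma_g$ have the same image in $\widehat W$.
\end{proof}

Let $D$ be the set of points of $S$ whose orthogonal projections to $P_1,\dots,P_{d-1}$ are all non-zero. The next statement is where Theorem \ref{rigid} is used.

\begin{pro}\label{plane}
Let $P$ be one of the planes $P_j$, and let $W\subset P^\perp$ be a subspace. Suppose that a $V$-system avoids $D$ and is continuous along $W$. Then there is a $V$-system with the same densities which avoids $D$ and is continuous along $W\oplus P$.
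\end{pro}
\begin{proof}
Identify $P$ with $K=K_j$, and use the notation of Section \ref{sec2}. Since $P_\A=\{y\in\A_K \,|\, y_w=y_{\bar w}=0\}$ is self-dual under $\psi$, the continuous characters of $P$ are exactly the points of $Y$.

We first make the system invariant under $T$. Let $\Delta$ be the simplex of probability vectors of length $k$. The law of the random function $u\mapsto(\tau_uf_i)_{i\leq k}$ is a translation-invariant measure on the compact space $\Delta^V$. The countable abelian group $T$ acts on this space through its action on $V$. Average the law over a F\o lner sequence $(\Phi_n)$ of $T$, and take a weak$^*$ limit along a subsequence. Together with the coordinates $f_i'$ at the origin, the limit is a $V$-system with the same densities, and
\begin{equation}\label{avg}
\langle\tau_uf_i',f_i'\rangle=\lim_{n}\frac1{|\Phi_n|}\sum_{t\in\Phi_n}\langle\tau_{tu}f_i,f_i\rangle,\quad u\in V.
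\end{equation}
This function of $u$ is $T$-invariant, and so is the spectral measure of $f_i'$. Since $T$ fixes $W$ pointwise, (\ref{avg}) shows that the new system is continuous along $W$.

Let $u\in D$. In the parametrisation of Lemma \ref{elements}(3), the projection of $tu$ to any one of the chosen planes is a rational function of the parameter. It is non-zero at infinity, which corresponds to $t=1$. Hence $tu\in D$ for all but finitely many $t\in T$. As $|\Phi_n|\to\infty$, (\ref{avg}) shows that the new system avoids $D$.

Now let $f_i''$ be the orthogonal projection of $f_i'$ onto $\Hh_P$. By Lemma \ref{cont}, this projection is a conditional expectation commuting with $\tau$. So the functions $f_i''$ define a $V$-system with the same densities, which is continuous along both $W$ and $P$. Writing $g=f_i'-f_i''$, we have
\[
\langle\tau_uf_i',f_i'\rangle=\langle\tau_uf_i'',f_i''\rangle+\langle\tau_ug,g\rangle.
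\]
It remains to show that the last term vanishes for $u\in D$.

Write $u=a+u'$, where $0\neq a\in P$ and $u'\in P^\perp$. By Lemma \ref{cont}, $\sigma_g$ is the restriction of the spectral measure of $f_i'$ to the set $\{\xi \,|\, \xi|_P\notin Y\}$. In particular it is $T$-invariant. Since $T$ fixes $u'$, the three positive measures
\[
\sigma_g,\qquad(1+\operatorname{Re}\xi(u'))\,\sigma_g,\qquad(1+\operatorname{Im}\xi(u'))\,\sigma_g
\]
are $T$-invariant. Their images in $\widehat P=X$ give no mass to $Y$. By Theorem \ref{rigid}, the function $\xi\mapsto\xi(a)$ has integral zero against each of them. Taking a linear combination, we conclude that
\[
\langle\tau_ug,g\rangle=\int\xi(a)\xi(u')\,d\sigma_g(\xi)=0.\qedhere
\]
\end{proof}

Let $\Spin$ denote the spin group of $Q$. It is connected and acts absolutely irreducibly on $V$. So for any place $v$, any $u\neq0$ in $V_v$ and any linear form $\ell\neq0$ on $V_v$, the regular function $\gamma\mapsto\ell(\gamma u)$ is non-zero. It follows that
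\begin{equation}\label{generic}
\{\gamma\in\Spin(F_v) \,|\, \ell(\gamma u)\neq0\}\ \mbox{ is open and dense in }\Spin(F_v).
\end{equation}
The following proposition lets us discard the isotropic places.

\begin{pro}\label{local}
Let $\tau$ be a strongly continuous unitary representation of $V_\A$. Let $u_0\in S$, and put $O=\Spin(\A)u_0$. For a place $v\notin\Sigma\cup\{v_0\}$, let $\pi_v$ be the orthogonal projection onto the vectors fixed by $V_v$. If a vector $g$ satisfies $\langle\tau_ug,g\rangle=0$ for all $u\in O$, then so does $\pi_vg$.
\end{pro}
\begin{proof}
Put $b(x,y)=Q(x+y)-Q(x)-Q(y)$. Choose isotropic vectors $e,e'\in V_v$ with $b(e,e')=1$, and let $M$ be the orthogonal complement of their span. Then $M$ is non-zero and non-degenerate, and $e^\perp=F_ve\oplus M$. For $z\in M$, the Eichler transformation
\[
E_z(x)=x+b(x,e)z-\big(b(x,z)+b(x,e)Q(z)\big)e
\]
is a unipotent isometry of $V_v$, so it comes from an element of $\Spin(F_v)$.

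Let $u\in O$ satisfy $b(u_v,e)\neq0$, and put $y(z)=E_z(u_v)-u_v\in V_v$. Then $u+y(z)\in O$ for all $z\in M$. Every character of $V_v$ has the form $\psi_v\circ\ell$, where $\psi_v$ is a fixed non-trivial character of $F_v$ and $\ell$ is a linear form. We have
\[
\ell(y(z))=b(u_v,e)\ell(z)-\ell(e)\big(b(u_v,z)+b(u_v,e)Q(z)\big).
\]
If $\ell$ vanishes on $e^\perp$, this polynomial in $z$ is zero. Otherwise it is either a non-zero linear form or has a non-degenerate quadratic part. In both cases the averages of $\psi_v(\ell(y(z)))$ over growing balls in $M$ tend to zero; in the quadratic case this is van der Corput's lemma.

By the spectral theorem, the averages of the operators $\tau_{y(z)}$ therefore converge strongly to the projection $\pi_e$ onto the vectors fixed by $e^\perp$. Averaging the identity $\langle\tau_{u+y(z)}g,g\rangle=0$ gives
\[
\langle\tau_u\pi_eg,\pi_eg\rangle=0.
\]
By (\ref{generic}) and continuity, this holds for all $u\in O$. We now repeat the argument for the vector $\pi_eg$, with $e'$ in place of $e$. Since $e^\perp+e'^\perp=V_v$, we have $\pi_{e'}\pi_e=\pi_v$.
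\end{proof}
\medskip

\noindent \textbf{Proof of Theorem \ref{techn}.}
The given system avoids $D$. Apply Proposition \ref{plane} for $j=1,\dots,d-1$ in turn, with $P=P_j$ and $W=W_j\cap P_j^\perp$. By (\ref{flag}), we arrive at a $V$-system with the original densities which avoids $D$ and is continuous along $V$.

By Lemma \ref{cont}, $\Hh_V$ is the $L^2$-space of a probability space, and it contains the functions $f_i$. On this space $\tau$ extends by uniform continuity to a strongly continuous unitary representation of $V_\A$. The new operators are strong limits of the old ones, so they fix the constants and preserve non-negativity. We have thus obtained a $V_\A$-system which avoids the closure of $D$.

We now use the strong approximation theorem \cite[Theorem 7.12]{PR}. It states that a simply connected semisimple $F$-group is dense in its group of $\A$-points, provided that none of its $F$-simple factors is compact at $v_0$. This applies to $\Spin$, because $d\geq3$ and $Q$ is isotropic at $v_0$.

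Let $u_0\in S$. Fix any place other than $v_0$. By (\ref{generic}), there is an open dense set of $\gamma\in\Spin(\A)$ for which $\gamma u_0$ has, at that place, a non-zero projection to every $P_j$. The elements of $\Spin(F)$ in this set are dense in $\Spin(\A)$, and they map $u_0$ into $D$. Hence our system avoids $\Spin(\A)u_0$.

Enumerate the places outside $\Sigma\cup\{v_0\}$ as $v_1,v_2,\dots$. The projections $\pi_{v_1}\cdots\pi_{v_n}$ decrease strongly to a projection $\pi$. By the mean ergodic theorem they fix the constants and preserve non-negativity and integrals, and so does $\pi$. Applying Proposition \ref{local} $n$ times and letting $n\to\infty$, we get
\[
\langle\tau_{u_0}\pi f_i,\pi f_i\rangle=0\quad\mbox{ for all }u_0\in S,\ i\in I.
\]
The function $\pi f_i$ is fixed by $\bigoplus_nV_{v_n}$, and hence by its closure. This closure consists of all elements of $V_\A$ which vanish at the places of $\Sigma$. So in the last identity we may replace $u_0$ by its image in $V_\Sigma$.

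Finally, $S$ is a smooth quadric with a rational point, so it satisfies weak approximation. That is, its image is dense in $\prod_{v\in\Sigma}S_v$. The functions $\pi f_i$ and the restriction of $\tau$ to $V_\Sigma$ therefore form the required system.
\qed
\bigskip

\noindent \textbf{Proof of Theorem \ref{meas}.}
Let $\chi'$ be the least number of measurable sets avoiding distance one which cover almost all of $\R^d$. Almost every translate of a given finite set lies in the union of such a cover, so $\chi(\R^d)\leq\chi'$ by compactness. Averaging over the translates of a finite set also gives $m_1(\R^d)\leq\alpha(\R^d)$.

For the reverse inequalities, let $F=\Q(\sqrt2)$, let $Q$ be the sum of $d$ squares, and let $r=1$. Then $V_\Sigma=\R^d\times\R^d$. Apply Theorem \ref{techn} to one of the systems (a) or (b), and restrict the resulting representation to the diagonal. We obtain an $\R^d$-system with the same densities which avoids the unit sphere.

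The map $x\mapsto\tau_xf_i$ is continuous into $L^2(\eta)$, so it has a jointly measurable version. Put
\[
E_i(\omega)=\{x\in\R^d \,|\, \tau_xf_i(\omega)>0\}.
\]
By Fubini's theorem, for almost every $\omega$ the following two statements hold. The sets $E_i=E_i(\omega)$ cover almost all of $\R^d$. For $i\in I$, the set $E_i\cap(E_i+u)$ is null for all $u$ in a fixed countable dense subset of the unit sphere. Translation is continuous in $L^1_{\rm loc}$, so the second statement extends to all unit vectors $u$. Hence, for $i\in I$, the set $E_i^*$ of Lebesgue density points of $E_i$ avoids distance one. It differs from $E_i$ by a null set.

In case (a), with $k=\chi(\R^d)$, the sets $E_i^*$ show that $\chi'\leq\chi(\R^d)$.

In case (b) we have $\delta_1\geq\alpha(F^d)\geq\alpha(\R^d)$. For each $R>0$, the expected volume of $E_1^*\cap(0,R)^d$ is at least $\delta_1R^d$. Choose $\omega$ for which the volume is at least this large, and repeat the set $E_1^*\cap(0,R)^d$ periodically along the lattice $(R+1)\Z^d$. The result is measurable, avoids distance one, and has density at least $\delta_1R^d/(R+1)^d$. Letting $R\to\infty$ gives $m_1(\R^d)\geq\alpha(\R^d)$.
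\qed

\end{document}
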